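\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Partitioning in the space of lines]{Kakeya maximal estimates via polynomial partitioning in the space of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kakeya maximal conjecture in $\R^n$ in the range $p\ge 1+\frac{1.5874}{n-1}$, and in a larger range when $4\le n\le 10$. The previous asymptotic constant was $1.7071\ldots$. It follows that Kakeya sets have Hausdorff dimension at least $1+0.6299(n-1)$, which in high dimensions improves both the Hausdorff and the Minkowski bounds of Katz and Tao. The estimates hold for all families of tubes satisfying the polynomial Wolff axioms.
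\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $0<\delta<1$. By a \emph{$\delta$-tube} we mean a solid cylinder in $\R^n$ of length one and radius $\delta$. A collection $\T$ of such tubes is \emph{direction-separated} if any two of their axes make an angle of at least $\delta$.

\begin{conjecture}[Kakeya maximal conjecture]\label{con:max}
If $p\ge\frac n{n-1}$ and $\eps>0$, then every direction-separated family $\T$ of $\delta$-tubes satisfies
\begin{equation}\label{eq:max}
\Big\|\sum_{T\in\T}\chi_T\Big\|_{L^p(\R^n)}\le C_{\eps,n}\,\delta^{-(n-1-n/p)-\eps}\Big(\sum_{T\in\T}|T|\Big)^{1/p}.
\end{equation}
\end{conjecture}

A \emph{Kakeya set} is a compact set containing a unit segment in each direction. Inequality \eqref{eq:max} forces such sets to have Hausdorff dimension at least $p'=p/(p-1)$; see \cite{Bourgain1991}. It is therefore convenient to measure progress by the size of $p'$.

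C\'ordoba \cite{Cordoba} settled the case $n=2$, and Wolff \cite{Wolff1995} reached $p'=\frac{n+2}2$ in general. Wang and Zahl \cite{WZ} proved that Kakeya sets in $\R^3$ have full dimension. Proofs of Conjecture~\ref{con:max} for $n=3$, and of full Hausdorff dimension for $n=4$, have recently been announced \cite{OAI3,OAI4}. For the maximal problem in $\R^4$, the planebrush argument of Katz and Zahl \cite{KZ} gives $p'=3.049$. This was raised to $3.054$ in \cite{BCCLXZ} and refined again in \cite{Moreira}, and related arguments give the Hausdorff dimension bound $3.073$ \cite{RC}. In high dimensions, Katz and Tao \cite{KT} used Bourgain's sum-difference method \cite{Bourgain1999} to prove \eqref{eq:max} for $p\ge1+\frac74\frac1{n-1}$. For $n\ge5$ the best known range is
\begin{equation}\label{eq:HRZ}
p'\le\max_{2\le k\le n}\min\Big\{n-k+2,\ \frac{n^2+k^2+n-k}{2n}\Big\}=(2-\sqrt2)n+O(1),
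\end{equation}
found independently by Hickman, Rogers and Zhang \cite{HRZ} and by Zahl \cite{Zahl}.

We work under a hypothesis of Guth and Zahl \cite{GZ} which is weaker than direction separation, using the formulation of Hickman and Rogers \cite{HR}.

\begin{definition}
A family $\T$ of $\delta$-tubes satisfies the \emph{$(D,N)$-polynomial Wolff axiom} if, for all $\lambda\ge\delta$ and all semialgebraic $S\subset\R^n$ of complexity at most $D$,
\[
\#\{T\in\T:|T\cap S|\ge\lambda|T|\}\le N\delta^{-(n-1)}\lambda^{-n}|S|.
\]
\end{definition}

By a theorem of Katz and Rogers \cite{KR}, direction-separated families have this property with $N=C_{\eps,n,D}\delta^{-\eps}$, for any $D$ and any $\eps>0$. For each $p$, the next conjecture therefore implies the previous one.

\begin{conjecture}[Guth--Zahl]\label{con:PWA}
If $p\ge\frac n{n-1}$ and $\eps>0$, then there is a $D=D_{\eps,n}$ such that every family $\T$ of $\delta$-tubes satisfying the $(D,N)$-polynomial Wolff axiom obeys
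\begin{equation}\label{eq:Kp}\tag{$\mathrm K_p$}
\Big\|\sum_{T\in\T}\chi_T\Big\|_{L^p(\R^n)}\le C_{\eps,n}N^{1-1/p}\delta^{-(n-1-n/p)-\eps}\Big(\sum_{T\in\T}|T|\Big)^{1/p}.
\end{equation}
\end{conjecture}

The main theorem of \cite{HR} gives both conjectures in a range which is asymptotically $p\ge1+\frac{1.763\ldots}{n-1}$. We prove the following.

\begin{theorem}\label{thm:main}
Let $n\ge4$. Conjectures \ref{con:max} and \ref{con:PWA} hold for $p\ge p_n$, where $p_n$ is given by Figure~\ref{fig:main} if $n\le10$, and otherwise
\[
p_n:=1+\frac1{\sigma(n-1)},\qquad \sigma:=\frac{55+7\sqrt{455}}{175+7\sqrt{455}}=0.62998\ldots
\]
In particular, both conjectures hold for $p\ge1+\frac{1.5874}{n-1}$.
\end{theorem}

\begin{figure}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|l|l|}
\hline
$n$ & $p_n$ & $p_n'$ & previous $p'$\\
\hline
4 & $25/17$ & $3.125$ & see above\\
5 & $11/8$ & $3.666\ldots$ & $3.6$ \cite{HRZ,Zahl}\\
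6 & $13/10$ & $4.333\ldots$ & $4$ \cite{Wolff1995}\\
7 & $124/99$ & $4.96$ & $4.857\ldots$ \cite{HRZ,Zahl}\\
8 & $67/55$ & $5.583\ldots$ & $5.25$ \cite{HRZ,Zahl}\\
9 & $130/109$ & $6.190\ldots$ & $6$ \cite{HRZ,Zahl}\\
10 & $191/163$ & $6.821\ldots$ & $6.5$ \cite{HRZ,Zahl}\\
\hline
\end{tabular}
\caption{Theorem~\ref{thm:main} in low dimensions. The last column refers to Conjecture~\ref{con:max}.}
\label{fig:main}
\end{figure}

To our knowledge the theorem is new, for both conjectures, in every dimension $n\ge4$. For the comparison when $n\ge11$, note that both entries of the minimum in \eqref{eq:HRZ} can be as large as $1+\frac58(n-1)$ only if $(3n+13)(3n+5)\ge16n(n-1)$, which requires $n\le10$. The theorem does fall short of the conjectured range, which corresponds to $\sigma=1$.

\begin{corollary}
Every Kakeya set in $\R^n$, $n\ge 4$, has Hausdorff dimension at least $p_n'\ge1+\sigma(n-1)$.
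\end{corollary}

For $n\ge5$ this exceeds the Katz--Tao bounds \cite{KT} of $(2-\sqrt2)(n-4)+3$ for the Hausdorff dimension and $1+(n-1)/1.675\ldots$ for the Minkowski dimension. When $n=4$ or $5$, the result announced in \cite{OAI4} gives the better value $4$.

The proofs of \eqref{eq:HRZ} use the dichotomy of Bourgain and Guth \cite{BG}. If the tubes through a point are transversal, one applies a multilinear estimate. If not, they occupy few caps of directions, and one rescales each cap. Our gain comes from the second case. We regard the tubes as points of $\R^{2(n-1)}$ and apply the polynomial partitioning of Guth and Katz \cite{GK} \emph{in that space}, with bounded degree $d$ as in \cite{ST}. If the family is genuinely $j$-dimensional, then each cell contains a proportion $O(d^{-j})$ of the tubes, whereas a $k$-dimensional set of tubes through a point meets only $O(d^k)$ cells. An induction closes when $k$ is small relative to $j$. Otherwise the points of interest lie near a variety of dimension $j-k+1$. So either $k$ is large and there is much transversality, or $j-k$ is small and the polynomial Wolff axiom shows that there are few tubes. The dimensions $j$ and $k$ depend on the resolution, and we make this comparison at all resolutions at once.

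To benefit from the small cells, the inductive statement must improve when there are few tubes. Such statements are familiar from x-ray estimates \cite{Wolff1998,LT} and from \cite{WZ,GWZ}. The non-transversal case was previously improved in $\R^4$, by a different method, in \cite{KZ}. Our transversal estimates are variants of those in \cite{GZ,HRZ,Zahl}, which build on \cite{Guth2018}. We also use Wolff's two-ends and hairbrush arguments \cite{Wolff1995}.

The plan of the paper is the following.
\begin{itemize}
\item Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:reduction}, Theorem~\ref{thm:main} is deduced from a family of transversal estimates and a proposition converting them into linear estimates.
\item Section~\ref{sec:algebra} collects the algebraic tools.
\item Section~\ref{sec:structure} proves the proposition. This is the main new step.
\item Section~\ref{sec:transversal} proves the transversal estimates.
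\end{itemize}

\section{Notational conventions}\label{sec:notation}

Throughout, $m:=n-1$, and points of $\R^n$ are written $z=(x,t)\in\R^m\times\R$. A \emph{line} is a point $\ell=(a,v)\in\R^{2m}$; we call $v$ its direction and put $\ell(t):=a+tv$. For $0<\delta\le1$ and an interval $I$, let
\[
T_\ell(I):=\{(x,t):t\in I,\ |x-\ell(t)|\le\delta\},\qquad T_\ell:=T_\ell([0,1]).
\]
Families $\LL$ of lines are finite and may contain repetitions, which are always counted. We write $\LL[z]:=\{\ell\in\LL:z\in T_\ell\}$ and $F_\LL(z):=\#\LL[z]$.

Balls $B(y,\rho)$ and neighbourhoods $N_\rho S$ are closed. If $A$ is a set of coordinates, then $\pi_A$ is the corresponding projection. The \emph{complexity} of a semialgebraic set is the least possible sum of the degrees of the polynomials in a description of it. A \emph{variety} is a real algebraic set, possibly singular or reducible, and $Z(Q)$ is the zero set of a polynomial $Q$.

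The constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$, $\eps$ and the exponents under discussion; other dependence is shown by subscripts. In each of Sections~\ref{sec:structure} and~\ref{sec:transversal} a large integer $M$ is fixed, on which these constants may also depend. There $A\lessapprox B$ means $A\lesssim\delta^{-C/M}B$, where $C$ depends only on $n$ and the exponents.

\section{Reduction to transversal estimates}\label{sec:reduction}

We use a form of the polynomial Wolff axiom that behaves exactly under rescaling. The complexity $D$ is always large and is suppressed from the terminology.

\begin{definition}
A family $\LL$ of lines in $[-1,1]^{2m}$ is a \emph{$(\delta,\Gamma)$-family} if
\begin{equation}\label{eq:family}
\#\{\ell\in\LL:T_\ell(I)\subseteq S\}\le\Gamma|I|^{-n}|S|
\end{equation}
for all intervals $I\subseteq[0,1]$ with $|I|\ge\delta$ and all semialgebraic $S\subset\R^n$ of complexity at most $D$.
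\end{definition}

This property passes to subfamilies and implies $\#\LL\lesssim\Gamma$. Since affine bijections preserve complexity, it also has the following two symmetries.
\begin{itemize}
\item[(R1)] If $\LL$ lies in a cube of side $2\rho$ centred at $\ell_0$, where $\delta\le\rho\le1$, then the map $(x,t)\mapsto(\rho^{-1}(x-\ell_0(t)),t)$ takes the $T_\ell$ to the tubes of a $(\delta/\rho,\rho^m\Gamma)$-family.
\item[(R2)] Let $I=[t_0,t_0+\tau]\subseteq[0,1]$ with $\tau\ge\delta$. Tile $\R^m$ by cubes of side $2\tau$ and group the lines according to the cube containing $\ell(t_0)$. Each point lies in sets $T_\ell(I)$ from $O(1)$ groups. For the group whose cube has centre $x_0$, the map $(x,t)\mapsto\tau^{-1}(x-x_0,t-t_0)$ takes the $T_\ell(I)$ to the tubes of a $(\delta/\tau,\Gamma)$-family.
\end{itemize}

\begin{definition}
Let $w\in[\delta,1]^m$ and $\theta>0$. A point $z$ is \emph{$(w,\theta)$-transversal} for $\LL$ if, for each $u$ with $w_u>\delta$ and each affine subspace $H\subset\R^m$ of dimension $u-1$,
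\[
\#\{(a,v)\in\LL[z]:\dist(v,H)\le w_u\}\le\theta F_\LL(z).
\]
\end{definition}

For real $0\le K\le m$, put
\[
W_K:=\prod_{u=1}^m w_u^{\min\{1,(K-u+1)_+\}}.
\]
Thus $W_K=w_1\cdots w_K$ for integer $K$, with geometric interpolation in between.

We say that \emph{$\BB(K,q,c)$ holds} if for each $\eta>0$ there are $\theta>0$ and $D$ with the following property. Let $\LL$ be a $(\delta,\Gamma)$-family, and let $X$ be a nonempty $\delta$-separated set of $(w,\theta)$-transversal points on which $\mu\le F_\LL<2\mu$. Then
\begin{equation}\label{eq:B}
\mu\,W_K\,s^q\lesssim_\eta\delta^{-\eta}(\#\LL)^{1-c}\,\Gamma^c,\qquad\text{where } s:=\frac{\mu\,\#X}{\#\LL}.
\end{equation}
Up to a factor of two, $s$ is the average number of points of $X$ in a tube.

\begin{theorem}\label{thm:trans}
\textup{(i)} Let $0\le K\le m$ and $0\le c_1\le\dots\le c_m$, and put $b_j:=K+c_1+\dots+c_j$. Then $\BB(K,b_m,c_m)$ holds, provided that
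\begin{equation}\label{eq:cj}
b_j\le j(1-c_j)\qquad\text{whenever }c_j>0.
\end{equation}
\textup{(ii)} $\BB(1,\frac n2,\frac12)$ holds.
\end{theorem}

When $K$ is an integer and equality holds in \eqref{eq:cj} for all $j>K$, part (i) has the exponents of \cite[Theorem 1.3]{Zahl}. Part (ii), which is needed only for $n=4$, is a version of the bilinear hairbrush estimate of \cite{TVV}. The next result takes the place of the Bourgain--Guth argument.

\begin{proposition}\label{prop:linear}
Suppose that $\BB(K,q,c)$ holds, with $q>0$ and $c\ge0$. Let $0\le\alpha\le1-c$ be such that $\beta:=(1-\alpha)m-q\ge0$, and put $k(j):=\lfloor\alpha j+\beta\rfloor+1$. Assume that
\begin{equation}\label{eq:cond}
(K-k(j))_+\le(1-c-\alpha)\big(m-j+k(j)\big)_+\qquad\text{for }j=0,1,\dots,2m.
\end{equation}
Let $p=1+1/q$. Then for each $\eps>0$ there is a $D$ such that all $(\delta,\Gamma)$-families satisfy
\begin{equation}\label{eq:sparse}
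\int F_\LL^p\lesssim\delta^{-\eps}\Phi(\LL),\qquad\text{where }\Phi(\LL):=\delta^n\,\#\LL\,\big((\#\LL)^\alpha\,\Gamma^{1-\alpha}\big)^{1/q}.
\end{equation}
\end{proposition}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
We first choose parameters with $1+1/q=p_n$.

\smallskip\noindent\emph{The case $n\ge11$.} Take $\alpha=\frac27$, $c=\frac{11}{35}$ and $K=\frac75(1-\sigma)m$. Define the nondecreasing function $f(y):=\min\{c,\frac12(1-K^2/y^2)_+\}$ and let $c_j:=\int_{j-1}^jf$. The function reaches $c$ at $J:=K/\sqrt{1-2c}<0.86m<m-1$, so $c_m=c$. Integration shows that $K+\int_0^yf\le y(1-f(y))$ for $y\ge K$, with equality on $[K,J]$. As $c_j\le f(j)$, this gives \eqref{eq:cj}. Moreover,
\[
q=b_m=cm+K\sqrt{1-2c}=\sigma m
\]
by the definition of $\sigma$. Hence $\beta=(1-\alpha)K-\alpha m>0$, and the inequality $k(j)>\alpha j+\beta$ rearranges to
\[
K-k(j)<\frac{\alpha}{1-\alpha}\big(m-j+k(j)\big).
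\]
Since $\frac\alpha{1-\alpha}=\frac25=1-c-\alpha$, condition \eqref{eq:cond} holds.

\smallskip\noindent\emph{The case $5\le n\le10$.} Take $K=n/2$ and the values below. Each list of nonzero $c_j$ ends with $c_m$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|l|c}
n&\alpha&\beta&\text{nonzero }c_j&q=b_m\\ \hline
5&\frac13&0&\frac16&\frac83\\
6&\frac13&0&\frac16,\ \frac16&\frac{10}3\\
7&\frac8{25}&\frac3{25}&\frac1{10},\ \frac9{50},\ \frac9{50}&\frac{99}{25}\\
8&\frac7{24}&\frac38&\frac16,\ \frac5{24},\ \frac5{24}&\frac{55}{12}\\
9&\frac{25}{84}&\frac37&\frac1{12},\ \frac{17}{84},\ \frac{17}{84},\ \frac{17}{84}&\frac{109}{21}\\
10&\frac{23}{84}&\frac57&\frac17,\ \frac{19}{84},\ \frac{19}{84},\ \frac{19}{84}&\frac{163}{28}
\end{array}
\]
In each row \eqref{eq:cj} holds, $1-c_m-\alpha=\frac12$ and $\beta=\lfloor m/2\rfloor(1-3\alpha)$. If $k=k(j)<K$, then $k\le\lfloor m/2\rfloor$, so $\alpha j<k-\beta\le3\alpha k$. Thus $j\le3k-1$ and $m-j+k\ge2(K-k)$, which is \eqref{eq:cond}.

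\smallskip\noindent\emph{The case $n=4$.} Theorem~\ref{thm:trans} gives $\BB(2,\frac94,\frac14)$ and $\BB(1,2,\frac12)$. Their geometric mean is $\BB(\frac32,\frac{17}8,\frac38)$. Take $\alpha=\frac18$, so that $\beta=1-c-\alpha=\frac12$. If $k(j)<K$, then $k(j)=1$ and $j\le3$, and \eqref{eq:cond} follows.

\smallskip\noindent\emph{From lines to tubes.} With $p=p_n$, Proposition~\ref{prop:linear} and the bound $\#\LL\lesssim\Gamma$ give
\begin{equation}\label{eq:dense}
\int F_\LL^p\lesssim\delta^{n-\eps}\,\Gamma^{p-1}\#\LL .
\end{equation}
Let $\T$ satisfy the $(D,N)$-polynomial Wolff axiom and put $\Gamma:=2^nN\delta^{-m}$. Applying the axiom to balls of radius $3$ shows that $\sum_T\chi_T\lesssim\Gamma$ everywhere. After splitting $\T$ into $O(1)$ parts and rotating, we may assume that all the axes are within angle $1/10$ of the $t$-axis. The core of $T$ is then the graph of a line $\ell$ over an interval $I_T$.

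Consider the maximal dyadic intervals $I\subseteq I_T$ of length at least $4\delta$. There are at most two of each length. The associated pieces $T_\ell(I)$, taken with radius $4\delta$, cover $T$ apart from a set of measure $O(\delta^n)$. If $I'\subseteq I$ has length at least $4\delta$, then $|T\cap T_\ell(I')|\ge\frac12|I'||T|$. So for each dyadic $I$, the construction in (R2) turns the pieces over $I$ into $(4\delta/|I|,\Gamma)$-families. Apply \eqref{eq:dense} to these, undo the scaling, and sum over the groups and over all $I$ of a given length. The pieces of that length contribute $O(\delta^{n-\eps}\Gamma^{p-1}\#\T)$ to the $p$th power of the norm. The uncovered sets obey the same bound, by their $L^1$ and $L^\infty$ estimates. There are $O(\log(2/\delta))$ lengths, and
\[
\delta^n\,\Gamma^{p-1}\#\T\sim N^{p-1}\delta^{n-mp}\sum_{T\in\T}|T|.
\]
This proves \eqref{eq:Kp} for $p=p_n$. Larger $p$ follow by interpolation with the $L^\infty$ bound.
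\end{proof}

The gain over \eqref{eq:HRZ} in high dimensions is mostly due to Proposition~\ref{prop:linear}. When all the $c_j$ vanish, Theorem~\ref{thm:trans}(i) uses nothing beyond the multilinear Kakeya inequality. Even then, the choice $\alpha=\frac{3-\sqrt5}2$ and $K=q=(1-\alpha)m$ satisfies \eqref{eq:cond}, and gives the range $p\ge1+\frac{1+\sqrt5}2\frac1{n-1}$.

\section{Semialgebraic sets and polynomial partitioning}\label{sec:algebra}

In this section we work in $\R^\nu$ with $\nu\le2m$. The following standard facts \cite{BCR} will be used freely. A set defined from sets of bounded complexity by a first-order formula of bounded length has bounded complexity, whatever the values of the real parameters in the formula. A subset of $\R$ of bounded complexity has boundedly many components. A set of bounded complexity lies in a variety of the same dimension and of bounded complexity.

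\begin{theorem}\label{thm:tools}
Let $V\subseteq\R^\nu$ be a variety of dimension at most $k$ and complexity at most $E$, and let $d\ge1$.
\begin{enumerate}
\item[(a)] \textup{(Wongkew \cite{Wongkew})} If $0<\rho\le r$, then $N_\rho V\cap B(y,r)$ can be covered by $O_E((r/\rho)^k)$ balls of radius $\rho$.
\item[(b)] \textup{(Guth--Katz \cite{GK})} For any finite family of points in $\R^\nu$, there is a polynomial $Q\ne0$ of degree at most $d$ such that each component of $\R^\nu\setminus Z(Q)$ contains a proportion $O(d^{-\nu})$ of the points.
\item[(c)] \textup{(Barone--Basu \cite{BB})} Given $O(1)$ polynomials of degree $O(d)$, divide $V$ according to their signs, which may be positive, negative or zero. The resulting sets have $O_E(d^k)$ connected components in total.
\end{enumerate}
\end{theorem}

We need to detect the dimension of a set at a given scale. For $k\ge1$, call a point $y\in S$ \emph{$(k,\rho)$-thick} if there is a set $A$ of $k$ coordinates such that $\pi_A(\overline S\cap B(y,\rho))$ contains a ball of radius $2^{-\nu}\rho/(\nu+1)$.

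\begin{lemma}\label{lem:thick}
\textup{(i)} If $S\subseteq\R^\nu$ has complexity at most $E$, then the points of $S$ which are not $(k,\rho)$-thick lie in $N_\rho V$, for some variety $V$ of dimension less than $k$ and complexity $O_E(1)$.

\textup{(ii)} For each set $A$ of $k$ coordinates, let $Q_A\neq0$ be a polynomial of degree at most $E$ in those coordinates. Then
\[
S:=\{y:\pi_Ay\in N_\rho Z(Q_A)\text{ for all }A\}
\]
lies in the $O_E(\rho)$-neighbourhood of a variety of dimension less than $k$ and complexity $O_E(1)$.
\end{lemma}

\begin{proof}
Both parts are trivial if $k>\nu$. For (i), we construct closed sets $\overline S=S_\nu\supseteq\dots\supseteq S_0$ of complexity $O_E(1)$ with $\dim S_i\le i$. At each point $y$ near which $S_i$ is an $i$-dimensional $C^1$ submanifold, let $A(y)$ be the first set of $i$ coordinates, in some fixed order, which maximises the Jacobian of $\pi_A$ on the tangent space. This Jacobian is at least $\binom\nu i^{-1/2}$ and $\pi_A$ is a contraction, so $|\pi_{A(y)}\xi|\ge2^{-\nu}|\xi|$ for all tangent vectors $\xi$. Let $U_i$ be the relatively open set of those points near which $A(\cdot)$ is defined and constant, and put $S_{i-1}:=S_i\setminus U_i$. Singular loci and relative boundaries of semialgebraic sets have smaller dimension, so $\dim S_{i-1}\le i-1$.

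Let $\rho':=\rho/(\nu+1)$. If $y\in S_i$ and $\dist(y,S_{i-1})>\rho'$, then $S_i\cap B(y,\rho')$ is a compact subset of $U_i$. Since $A(\cdot)$ is constant along paths in $U_i$, every segment of length $2^{-\nu}\rho'$ starting at $\pi_{A(y)}y$ lifts to a path in $U_i$ of length at most $\rho'$ starting at $y$. Hence $\pi_{A(y)}(S_i\cap B(y,\rho'))$ contains a ball of radius $2^{-\nu}\rho'$.

Now start from a point of $S$ and move from $S_i$ to $S_{i-1}$, for $i=\nu,\nu-1,\dots,k$, for as long as this can be done with a step of length at most $\rho'$. If we are stopped, the previous paragraph shows that the starting point is $(k,\rho)$-thick. Otherwise it lies in $N_\rho S_{k-1}$. This proves (i).

In (ii), Theorem~\ref{thm:tools}(a) shows that every ball contained in $N_\rho Z(Q_A)$ has radius $O_E(\rho)$. So $S$ has no $(k,C\rho)$-thick points when $C=O_E(1)$ is large, and (i) applies.
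\end{proof}

\section{Finding polynomial structure in the space of lines}\label{sec:structure}

Here we prove Proposition~\ref{prop:linear}. Fix $\eps>0$ and an integer $M$ so large that every loss $\delta^{-C/M}$ below is at most $\delta^{-\eps}$. Let $\theta$ be supplied by $\BB(K,q,c)$ with $\eta=1/M$, and put
\[
\rho_i:=\delta^{i/M},\qquad0\le i\le M.
\]

First we integrate the hypothesis. If $U$ is the set of $(w,\theta)$-transversal points of a $(\delta,\Gamma)$-family $\LL$, then
\begin{equation}\label{eq:Bint}
\int_UF_\LL^p\lessapprox\delta^n\,\#\LL\,\big(W_K^{-1}(\#\LL)^{1-c}\,\Gamma^c\big)^{1/q}.
\end{equation}
Indeed, the region where $F_\LL\le\delta^m\#\LL$ contributes $O(\delta^{m+m/q}(\#\LL)^p)$. This is acceptable because $q\le m$ and $\#\LL\lesssim\Gamma$. The rest of $U$ splits into $O(\log(2/\delta))$ sets on which $\mu\le F_\LL<2\mu$. If $X$ is a maximal $\delta$-separated subset of one of these, then that set contributes $O(\delta^n\mu^p\#X)=O(\delta^n\#\LL\,(\mu s^q)^{1/q})$, and we apply \eqref{eq:B}.

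\subsection*{Setting up the induction}
Fix $\delta_0>0$, and let $\Lambda$ be the least constant such that $\int F_\LL^p\le\Lambda\delta^{-\eps}\Phi(\LL)$ for all $(\delta,\Gamma)$-families with $\delta\ge\delta_0$. It is finite, because
\begin{equation}\label{eq:trivial}
\int F_\LL^p\lesssim\delta^m(\#\LL)^p\lesssim\delta^{-1}\Phi(\LL).
\end{equation}
We must bound $\Lambda$ independently of $\delta_0$. Since $(1-\alpha)m=q+\beta$, the rescaling (R1) gives
\begin{equation}\label{eq:R1}
\int F_\LL^p\le\rho^{\eps+\beta/q}\Lambda\delta^{-\eps}\Phi(\LL)
\end{equation}
whenever $\LL$ lies in a cube of side $2\rho$ with $\delta\le\rho\le1$. Since $\Phi$ is superadditive, (R2) gives
\begin{equation}\label{eq:R2}
\int_{\R^m\times I}F_\LL^p\lesssim|I|^\eps\Lambda\delta^{-\eps}\Phi(\LL)
\end{equation}
whenever $I\subseteq[0,1]$ and $|I|\ge\delta$.

A \emph{pattern} is a set $\cA$ of pairs $(i,A)$, with $1\le i\le M$ and $\emptyset\ne A\subseteq\{1,\dots,2m\}$, such that $(i,A)\in\cA$ implies $(i',A)\in\cA$ for $1\le i'\le i$. Say that $\LL$ is \emph{$(\cA,E)$-algebraic} if for each $(i,A)\in\cA$ there is a polynomial $Q_{i,A}\ne0$ of degree at most $E$ with
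\begin{equation}\label{eq:alg}
\pi_A\ell\in N_{3\rho_i}Z(Q_{i,A})
\end{equation}
for all $\ell\in\LL$.

\begin{lemma}\label{lem:pattern}
For every pattern $\cA$ and all $E\ge1$ and $\gamma>0$, there is a constant $C$, independent of $\delta_0$, with the following property. If $D\ge C$, then every $(\cA,E)$-algebraic $(\delta,\Gamma)$-family with $\delta\ge\delta_0$ satisfies
\[
\int F_\LL^p\le(\gamma\Lambda+C)\,\delta^{-\eps}\Phi(\LL).
\]
\end{lemma}

With $\cA=\emptyset$ and $\gamma=1/2$ this gives $\Lambda\le2C$, which is Proposition~\ref{prop:linear}.

There are finitely many patterns, so in proving the lemma we may assume it for all patterns strictly containing $\cA$, with every choice of $E$ and $\gamma$. By \eqref{eq:trivial}, we may also assume that $\delta$ is small in terms of $M$, $E$ and $\gamma$. Fix $\LL$ as in the lemma and write $\Xi:=\delta^{-\eps}\Phi(\LL)$.

For each $i$ choose a largest set of coordinates $A_i$, possibly empty, with $(i,A_i)\notin\cA$. Define
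\[
j_i:=\#A_i,\qquad k_i:=k(j_i),\qquad r_i:=j_i-k_i,\qquad\Delta:=\prod_{i=1}^M\delta^{(m-r_i)_+/M}.
\]
The $j_i$ are nondecreasing in $i$. As $0\le\alpha\le1$, so are the $k_i$ and the $r_i$.

\subsection*{Step 1: a small semialgebraic set}
Let $P\supseteq\LL$ be the set of all $\ell\in[-1,1]^{2m}$ which satisfy \eqref{eq:alg} for every $(i,A)\in\cA$. Each set $A$ of $j_i+1$ coordinates has $(i,A)\in\cA$. By Lemma~\ref{lem:thick}(ii), $P$ therefore lies within $O_E(\rho_i)$ of a variety of dimension at most $j_i$ and complexity $O_E(1)$.

Let $h$ be the largest index with $r_h<m$, or $h=1$ if there is none. We apply Theorem~\ref{thm:tools}(a) to pass from scale $\rho_{i-1}$ to scale $\rho_i$, for $i=1,\dots,h$. This shows that
\begin{equation}\label{eq:coverP}
P\text{ is covered by }O_E\big(\delta^{-(j_1+\dots+j_h)/M}\big)\text{ balls of radius }\rho_h.
\end{equation}

For $z\in\R^n$ let $P_z^h:=\{\ell\in P:z\in T_\ell\}$. For $i=h-1,\dots,1$, let $P_z^i$ be the set of $(k_i,\rho_i)$-thick points of $P_z^{i+1}$. Put
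\[
G:=\{z:P_z^1\ne\emptyset\},\qquad G^+:=\{(x',t):|x'-x|\le2\delta\text{ for some }(x,t)\in G\}.
\]
All of these sets are semialgebraic of complexity $O_E(1)$. We claim that
\begin{equation}\label{eq:G}
|G^+|\lessapprox_E\Delta.
\end{equation}

If $\ell\in P_z^i$ and $i<h$, then by thickness $P_z^{i+1}\cap B(\ell,\frac32\rho_i)$ contains $\gtrsim\delta^{-k_i/M}$ points which are $5\rho_{i+1}$-separated. By downward induction on $i$, it follows that $P_z^h\cap B(\ell,2\rho_i)$ contains a $\rho_h$-separated set of cardinality $\gtrsim\delta^{-(k_i+\dots+k_{h-1})/M}$. As $k_h=O(1)$, for each $z\in G$ the set $P_z^h$ contains a $\rho_h$-separated set of cardinality $\gtrapprox\delta^{-(k_1+\dots+k_h)/M}$.

If $|x-x'|\ge5\rho_h$, then $P^h_{(x,t)}$ and $P^h_{(x',t)}$ are at distance at least $\rho_h$ from each other. Comparing with \eqref{eq:coverP}, we see that each horizontal slice of $G$ is covered by $\lessapprox_E\delta^{-(r_1+\dots+r_h)/M}$ balls of radius $5\rho_h$. Hence
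\[
|G^+|\lessapprox_E\rho_h^m\,\delta^{-(r_1+\dots+r_h)/M}\lessapprox\Delta,
\]
by the choice of $h$ and the monotonicity of the $r_i$. This proves \eqref{eq:G}.

Choose $E_1=O_E(1)$ which bounds the complexity of all affine subspaces of $\R^{2m}$, and of all the varieties obtained by applying Lemma~\ref{lem:thick}(i) to the sets $P_z^i$. Let $\theta_1:=\min\{\theta/2,1/M\}$. Call $z$ \emph{broad} if $F_\LL(z)>0$ and
\begin{equation}\label{eq:broad}
\#\big(\LL[z]\cap N_{3\rho_i}V\big)\le\theta_1F_\LL(z)
\end{equation}
for every $1\le i\le M$ and every variety $V\subseteq\R^{2m}$ of dimension less than $k_i$ and complexity at most $E_1$. Call all other points \emph{narrow}.

Every broad point belongs to $G$. Indeed, $\LL[z]\subseteq P_z^h$, and each of the $h-1<M$ passages from $P_z^{i+1}$ to $P_z^i$ removes at most $F_\LL(z)/M$ of these lines.

\subsection*{Step 2: the narrow points}
Let $d$ be a large integer, to be chosen in terms of $E$ and $\gamma$. We may assume that $3\rho_1\le1/d$. For each $i$, apply Theorem~\ref{thm:tools}(b) to $\pi_{A_i}\LL$ to obtain a polynomial $Q_i$, and let
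\[
\WW_i:=\{\ell\in\LL:\pi_{A_i}\ell\in N_{3\rho_i}Z(Q_i)\}.
\]
If $A_i=\emptyset$, take $Q_i=1$ and $\WW_i=\emptyset$. Divide $\LL\setminus\WW_i$ into classes according to the component of $\{Q_i\ne0\}$ containing $\pi_{A_i}\ell$ and the cube of the grid $d^{-1}\mathbb Z^{2m}$ containing $\ell$. Let $\mathcal O_i$ be the collection of classes. Each has $O(d^{-j_i}\#\LL)$ members, so \eqref{eq:R1} gives
\begin{equation}\label{eq:cells}
\sum_{\OO\in\mathcal O_i}\int F_\OO^p\lesssim d^{-\eps-(\alpha j_i+\beta)/q}\Lambda\Xi.
\end{equation}

Let $V$ be as in \eqref{eq:broad}. We claim that $N_{3\rho_i}V$ meets $O_E(d^{k_i-1})$ classes. Apply Theorem~\ref{thm:tools}(c) to $Q_i\circ\pi_{A_i}$ and the $2m$ polynomials $\prod_{|l|\le2d}(y_u-l/d)$, where $1\le u\le2m$. This divides $V$ into $O_E(d^{k_i-1})$ connected sets. Suppose that $\ell\in\LL\setminus\WW_i$ is within $3\rho_i$ of $y\in V$. Then $\pi_{A_i}\ell$ and $\pi_{A_i}y$ lie in the same component of $\{Q_i\ne0\}$, and $|\ell-y|\le1/d$. The connected set containing $y$ projects into that component and lies in a single closed cube of the grid. It therefore determines the class of $\ell$ up to $O(1)$ choices, which proves the claim.

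At a narrow point with $F_\LL(z)>0$, inequality \eqref{eq:broad} fails for some $i$ and $V$. By the claim and H\"older's inequality,
\[
F_\LL(z)^p\lesssim_E\sum_{i=1}^M\Big(F_{\WW_i}(z)^p+d^{(k_i-1)/q}\sum_{\OO\in\mathcal O_i}F_\OO(z)^p\Big).
\]
Now $k_i-1\le\alpha j_i+\beta$. By \eqref{eq:cells}, the terms involving the classes thus have integral $O_E(d^{-\eps}\Lambda\Xi)$. We fix $d$ so that this is at most $\frac\gamma3\Lambda\Xi$.

If $A_i\neq\emptyset$, then $\WW_i$ is $(\cA',\max\{E,d\})$-algebraic for the strictly larger pattern $\cA':=\cA\cup\{(i',A_i):1\le i'\le i\}$. We apply the induction hypothesis to it, with a sufficiently small number in place of $\gamma$. Altogether,
\begin{equation}\label{eq:narrow}
\int_{\text{narrow}}F_\LL^p\le\big(\tfrac{2\gamma}3\Lambda+O_{E,\gamma}(1)\big)\Xi.
\end{equation}

\subsection*{Step 3: the broad points}
Divide $[0,1]$ into intervals $I$ of equal length $\tau$, to be chosen in terms of $E$ and $\gamma$. Let $\LL_1$ consist of the $\ell\in\LL$ such that $T_\ell(I)\subseteq G^+$ for at least one of these intervals, and let $\LL_2:=\LL\setminus\LL_1$. If $D$ is large, then \eqref{eq:family} and \eqref{eq:G} give
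\begin{equation}\label{eq:L1}
\#\LL_1\lessapprox_{E,\tau}\Gamma\Delta.
\end{equation}

For $\ell\in\LL_2$, the set of heights at which $T_\ell$ meets $G$ has $O_E(1)$ components and contains none of the intervals $I$. It therefore meets $O_E(1)$ of them. Apply \eqref{eq:R2}, for each $I$, to those $\ell\in\LL_2$ for which $T_\ell(I)$ meets $G$. Summing over $I$,
\[
\int_GF_{\LL_2}^p\lesssim_E\tau^\eps\Lambda\Xi.
\]
We may thus fix $\tau$ so that the broad points with $F_{\LL_2}\ge F_\LL/2$ contribute at most $\frac\gamma3\Lambda\Xi$ to $\int F_\LL^p$.

There remain the broad points $z=(x,t)$ with $F_{\LL_1}(z)\ge F_\LL(z)/2$. For $1\le u\le m$, let $w_u:=\rho_i$, where $i$ is the least index with $k_i\ge u$; if there is no such index, let $w_u:=\delta$. Let $H\subset\R^m$ be an affine subspace of dimension $u-1$. The lines of $\LL[z]$ with direction within $w_u$ of $H$ lie within $3w_u$ of $\{(x-tv,v):v\in H\}$, which also has dimension $u-1$. By \eqref{eq:broad}, $z$ is therefore $(w,\theta)$-transversal for $\LL_1$.

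Since $w_u\ge\delta^{(1+\#\{i\,:\,k_i<u\})/M}$, condition \eqref{eq:cond} yields
\[
W_K\gtrapprox\prod_{i=1}^M\delta^{(K-k_i)_+/M}\ge\Delta^{1-c-\alpha}.
\]
Combining this with \eqref{eq:L1},
\[
W_K^{-1}(\#\LL_1)^{1-c}\,\Gamma^c\lessapprox_{E,\tau}\Delta^{-(1-c-\alpha)}(\#\LL)^\alpha(\Gamma\Delta)^{1-c-\alpha}\,\Gamma^c=(\#\LL)^\alpha\,\Gamma^{1-\alpha}.
\]
By \eqref{eq:Bint} for $\LL_1$ and the choice of $M$, the remaining points contribute $O_{E,\gamma}(\Xi)$. Together with \eqref{eq:narrow}, this proves Lemma~\ref{lem:pattern}, and hence Proposition~\ref{prop:linear}. \qed

\section{Proof of Theorem~\ref{thm:trans}}\label{sec:transversal}

Fix a large integer $M$. It suffices to prove \eqref{eq:B} with $\lessapprox$ in place of $\lesssim_\eta\delta^{-\eta}$, for $\theta:=M^{-m}/8$ and $D$ large in terms of $M$. We use two known results.

\begin{theorem}[Multilinear Kakeya \cite{BCT,Guth2010}, in the form of \cite{CV}]\label{thm:MK}
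For $1\le k\le m$ and any finite family $\T$ of $\delta$-tubes, with unit direction vectors $\mathrm{dir}(T)$,
\[
\int\Big(\sum_{T_0,\dots,T_k\in\T}\chi_{T_0}\cdots\chi_{T_k}\,|\mathrm{dir}(T_0)\wedge\dots\wedge\mathrm{dir}(T_k)|\Big)^{1/k}\lesssim\delta^n(\#\T)^{1+1/k}.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{HRZ}, \cite[Theorem 1.9]{Zahl}}]\label{thm:nested}
Let $0\le j<m$ and $\delta\le\tau_j\le\dots\le\tau_{m-1}\le1$. For $j\le i<m$, let $V_i\subset\R^n$ be a variety of dimension at most $i+1$ and complexity at most $E$. If $z_0\in\R^n$ and $\T$ is a direction-separated family of $\delta$-tubes such that
\[
|T\cap N_{2\delta}V_i\cap B(z_0,\tau_i)|\ge\tau_i|T|\qquad\text{for all }T\in\T\text{ and }j\le i<m,
\]
then $\#\T\lesssim_{E,\eta}\delta^{-m-\eta}\prod_{i=j}^{m-1}(\delta/\tau_i)$ for every $\eta>0$.
\end{theorem}

In \cite{Zahl} the varieties are nested, which can be arranged by taking unions. A projective transformation transfers this theorem to our setting.

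\begin{lemma}\label{lem:nested}
Let $\tau_i$, $V_i$ and $z_0$ be as in Theorem~\ref{thm:nested}. Let $P$ be the set of $\ell\in[-1,1]^{2m}$ for which there is a $t\in[0,1]$ with $|(\ell(t),t)-z_0|\le E\tau_j$ and
\begin{equation}\label{eq:tangent}
(\ell(t'),t')\in N_{E\delta}V_i\qquad\text{whenever }|t'-t|\le\tau_i\text{ and }j\le i<m.
\end{equation}
If $D$ is large in terms of $E$, then every $(\delta,\Gamma)$-family $\LL$ satisfies
\[
\#(\LL\cap P)\lessapprox_E\Gamma\prod_{i=j}^{m-1}\frac\delta{\tau_i}.
\]
\end{lemma}

\begin{proof}
Discarding indices with $\tau_i\lesssim_E\delta$, we may assume that each $\tau_i/\delta$ is large in terms of $E$. Let $\kappa>0$ be small in terms of $n$. By splitting $P$ into $O_E(1)$ parts and moving $z_0=(x_0,t_0)$, we may replace $E\tau_j$ by $\kappa^2\tau_j$ and assume that $t_0\in[0,1]$ and $|x_0|\lesssim1$.

Choose an interval $I\subseteq[0,1]$ of length $1/4$ at distance at least $1/4$ from $t_0$, and fix $t_1\in I$. The map $\Psi(x,t):=(t-t_1)^{-1}(x,1)$ is bi-Lipschitz on $B(z_0,1/8)$, with constants depending only on $n$. It sends the graph of $\ell$ into a line parallel to $(\ell(t_1),1)$. It also sends $V_i\cap B(z_0,1/8)$ into a variety $V_i'$ of dimension at most $i+1$ and complexity $O_E(1)$.

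For $\ell\in P$, the image line passes within $O(\kappa^2\tau_j)$ of $\Psi(z_0)$, and inside $B(\Psi(z_0),2\kappa\tau_i)$ it stays within $\delta'\sim_E\delta$ of $V_i'$. So Theorem~\ref{thm:nested} applies to $\delta'$-tubes about these lines, with centre $\Psi(z_0)$ and radii $\kappa\tau_i$. It shows that $\{\ell(t_1):\ell\in P\}$ is covered by $\lessapprox_E\delta^{-m}\prod_i(\delta/\tau_i)$ balls of radius $\delta$. Integrating in $t_1$, the set $S:=\bigcup_{\ell\in P}T_\ell(I)$ has measure $\lessapprox_E\prod_i(\delta/\tau_i)$. It has complexity $O_E(1)$, so \eqref{eq:family} finishes the proof.
\end{proof}

\subsection*{Proof of part (i)}
Fix $\LL$, $X$ and $\mu$ as in \eqref{eq:B}, and put $c_0:=0$ and $b_0:=K$. Let $E=O(1)$ be a large constant. For $0\le j\le m$, a \emph{$j$-configuration} consists of:
\begin{itemize}
\item scales $\delta\le\tau_j\le\dots\le\tau_m=1$ and, for $j\le i<m$, varieties $V_i$ of dimension at most $i+1$ and complexity at most $E$;
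\item a nonempty set $Y\subseteq X$ of diameter at most $4n\tau_j$;
\item for each $z=(x,t)\in Y$, a family $\LL_z\subseteq\LL[z]$ of at least $M^{j-m}\mu$ lines, each of which satisfies \eqref{eq:tangent}.
\end{itemize}
For nonempty $Y'\subseteq Y$, write
\[
L(Y'):=\#\bigcup_{z\in Y'}\LL_z,\qquad s(Y'):=\frac{\mu\,\#Y'}{L(Y')},\qquad\Gamma_j:=\Gamma\prod_{i=j}^{m-1}\frac\delta{\tau_i}.
\]
Lemma~\ref{lem:nested}, and the fact that a tube contains $O(\tau_j/\delta)$ points of $Y$, give
\begin{equation}\label{eq:config}
L(Y)\lessapprox\Gamma_j,\qquad s(Y)\lesssim\tau_j/\delta.
\end{equation}
We prove by induction on $j$ that every $j$-configuration satisfies
\begin{equation}\label{eq:claim}
\mu\,W_K\,s(Y)^{b_j}\lessapprox L(Y)^{1-c_j}\,\Gamma_j^{c_j}.
\end{equation}
Part (i) follows from the case $j=m$, $Y=X$ and $\LL_z=\LL[z]$.

\smallskip\noindent\emph{The case $c_j=0$.} Here $b_j=K$. Enlarge the families $\LL_z$ by adjoining to each line $(a,v)$ the lines $(a,v+\delta\mathbf e_1),\dots,(a,v+\delta\mathbf e_m)$. For any affine subspace $H$ of dimension $u-1<m$, each enlarged family has $\gtrsim\mu$ lines whose directions are at distance $\gtrsim w_u$ from $H$. If $w_u>\delta$, this follows from transversality and the choice of $\theta$. If $w_u=\delta$, it holds for one of the $n$ versions of each original line.

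Let $1\le k\le m$. Choosing lines one at a time, we find for each $z\in Y$ at least a constant times $\mu^{k+1}$ tuples with $|(v_0,1)\wedge\dots\wedge(v_k,1)|\gtrsim W_k$. After fattening by a constant factor, their tubes contain $B(z,\delta)$. Theorem~\ref{thm:MK} now gives $\#Y(\mu^{k+1}W_k)^{1/k}\lesssim L(Y)^{1+1/k}$, that is,
\[
\mu\,W_k\,s(Y)^k\lesssim L(Y).
\]
This also holds for $k=0$. A weighted geometric mean of the cases $k=\lfloor K\rfloor$ and $k=\lceil K\rceil$ gives \eqref{eq:claim}.

\smallskip\noindent\emph{The case $c_j>0$: finding a variety.} Inequality \eqref{eq:claim} is an upper bound for $\#Y/L(Y)^e$, where $e:=1+(1-c_j)/b_j$. By \eqref{eq:cj}, $e\ge1+1/j$. Since $\#Y\lesssim\delta^{-n}$, we may replace $Y$ by a nonempty subset $Y'$ which maximises $(\#Y')^{1-1/M}/L(Y')^e$. After this replacement,
\begin{equation}\label{eq:stable}
\frac{L(Y')}{L(Y)}\ge\Big(\frac{\#Y'}{\#Y}\Big)^{(1-1/M)j/(j+1)}\qquad\text{for all }Y'\subseteq Y.
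\end{equation}

For each set $A$ of $j+1$ coordinates of $\R^n$, apply Theorem~\ref{thm:tools}(b) to $\pi_AY$ to obtain a polynomial $Q_A$ of degree at most $d$. For each component $O$ of $\{Q_A\ne0\}$, let $Y_O$ be the set of $z\in Y$ with $\pi_Az\in O\setminus N_\delta Z(Q_A)$. A tube meets at most $d+1$ of the $Y_O$, because the projection of its core enters the corresponding components. Using \eqref{eq:stable} and $\#Y_O\lesssim d^{-j-1}\#Y$, we obtain
\[
d+1\ge\sum_O\frac{L(Y_O)}{L(Y)}\gtrsim d^{1+j/M}\sum_O\frac{\#Y_O}{\#Y}.
\]
Hence, if $d=O(1)$ is large, at least half of the points $z\in Y$ satisfy $\pi_Az\in N_\delta Z(Q_A)$ for every $A$. Passing to these points reduces $\#Y/L(Y)^e$ by at most a factor of two. By Lemma~\ref{lem:thick}(ii), we may therefore assume that $Y$ lies within $O(\delta)$ of a variety $V_{j-1}$ of dimension at most $j$ and complexity $O(1)$. These bounds do not depend on $E$.

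\smallskip\noindent\emph{The case $c_j>0$: lowering the dimension.} For each line, the set
\[
J_\ell:=\{t\in[-1,2]:(\ell(t),t)\in N_{E\delta}V_{j-1}\}
\]
has $O(1)$ boundary points. If $E$ is large, then $[t-\delta,t+\delta]\subseteq J_\ell$ whenever $z=(x,t)\in Y$ and $\ell\in\LL_z$. We pigeonhole first the lines at each point and then the points. This gives a $\lambda\in\{\delta^{1/M},\delta^{2/M},\dots,\delta\}$ and a set $Y_1$ of at least $\#Y/M$ points $z=(x,t)$, each with a family $\LL_z'\subseteq\LL_z$ of at least $\#\LL_z/M$ lines, such that
\[
\lambda\le\dist(t,\partial J_\ell)\le2\delta^{-1/M}\lambda\qquad\text{for }\ell\in\LL_z'.
\]

Put $\tau_{j-1}:=\min\{\lambda,\tau_j\}$ and cut $Y_1$ by a grid of cubes of side $\tau_{j-1}$. Each nonempty piece, equipped with the families $\LL_z'$, is a $(j-1)$-configuration. A given line is used by $\lessapprox1$ pieces. Indeed, if $\tau_{j-1}=\tau_j$ there are only $O(1)$ pieces, and otherwise the heights at which $\ell$ is used lie within $2\delta^{-1/M}\tau_{j-1}$ of $\partial J_\ell$.

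Consequently some piece $Y'$ has $s(Y')\gtrapprox s(Y)$ and $L(Y')\le L(Y)$, where the quantities for $Y'$ are computed with the $\LL_z'$. By \eqref{eq:config} for this piece,
\[
L(Y')\lessapprox\Gamma_{j-1}\lessapprox\Gamma_j/s(Y).
\]
The induction hypothesis and the inequality $c_{j-1}\le c_j$ now give
\begin{align*}
\mu\,W_K\,s(Y)^{b_{j-1}}&\lessapprox L(Y')^{1-c_{j-1}}\,\Gamma_{j-1}^{c_{j-1}}\lessapprox L(Y')^{1-c_j}\,\Gamma_{j-1}^{c_j}\\
&\lessapprox L(Y)^{1-c_j}\,\Gamma_j^{c_j}\,s(Y)^{-c_j}.
\end{align*}
As $b_j=b_{j-1}+c_j$, this is \eqref{eq:claim}. \qed

\subsection*{Proof of part (ii)}
Since $\mu\le\#\LL\lesssim\Gamma$, we may assume that $s$ is large. Note also that $s\lesssim\delta^{-1}$. Call a line \emph{popular} if its tube contains at least $s/4$ points of $X$. At least half of the points of $X$ lie in at least $\mu/2$ popular tubes. By transversality, there are $\gtrsim\mu^2\#X$ triples $(z,\ell_0,\ell)$ such that $z\in X$, both lines are in $\LL[z]$, the line $\ell$ is popular, and the directions satisfy $|v-v_0|+\delta\ge w_1$. Fix an $\ell_0$ which occurs in $\gtrsim\mu s$ triples. Two tubes with directions $v,v'$ share $O((|v-v'|+\delta)^{-1})$ points of $X$. So there is a family $\HH$ of popular lines whose tubes meet $T_{\ell_0}$, with
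\[
\#\HH\gtrsim\mu sw_1.
\]

For $\ell\in\HH$, let $t_\ell$ be a height at which $T_\ell$ meets $T_{\ell_0}$. Let $Y_\ell$ be the set of $(x,t)\in X\cap T_\ell$ with $|t-t_\ell|\ge\kappa s\delta$, where $\kappa\sim1$ is small enough that $\#Y_\ell\gtrsim s$. If $(x,t)\in Y_\ell\cap Y_{\ell'}$, then
\[
(t-t_{\ell'})(v'-v_0)=(t-t_\ell)(v-v_0)+O(\delta),
\]
so $v'-v$ lies within $O(1/s)$ of the span of $v-v_0$. If also $|v'-v|+\delta\sim\phi$, then $T_{\ell'}$ lies in a prism of volume $O(\phi s^{1-m})$ which depends only on $\ell$ and $\phi$. By \eqref{eq:family} there are $O(\Gamma\phi s^{1-m})$ such lines $\ell'$, and each has $\#(Y_\ell\cap Y_{\ell'})\lesssim1/\phi$. Summing over dyadic $\phi$ and using the Cauchy--Schwarz inequality,
\[
(s\,\#\HH)^2\lesssim\#X\sum_{\ell,\ell'\in\HH}\#(Y_\ell\cap Y_{\ell'})\lessapprox\#X\,\#\HH\,\Gamma s^{1-m}.
\]
Substituting $\#X=s\,\#\LL/\mu$ and the lower bound for $\#\HH$ gives $\mu^2w_1s^n\lessapprox\Gamma\,\#\LL$. As $w_1\le1$, this implies $\BB(1,\frac n2,\frac12)$. \qed

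\end{document}
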